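\documentclass[11pt,a4paper,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\de}{\mathrm{d}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\jj}{\mathfrak{j}}
\newcommand{\ve}{\varepsilon}
\newcommand{\weak}{\rightharpoonup}
\newcommand{\DEC}{\mathsf{DEC}}
\newcommand{\WEC}{\mathsf{WEC}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Q}{\mathcal{Q}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\vol}{Vol}
\DeclareMathOperator{\Area}{Area}
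\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\title[Stability of the dominant energy condition]{On the stability of the dominant energy condition under uniform convergence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the dominant energy condition is closed in the $C^0$ topology: if smooth Lorentzian metrics satisfying it converge locally uniformly to a smooth Lorentzian metric, then the limit satisfies it too. The result holds in every dimension and for every cosmological constant. It needs no bound on derivatives, no gauge condition and no causality assumption. It is a Lorentzian counterpart of Gromov's theorem on $C^0$ limits and scalar curvature.

The proof combines a stability inequality for suitably chosen spacelike slices, spinors concentrating at a point, and a maximum principle for non-smooth null hypersurfaces which survives uniform convergence of the metrics.

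Two applications are given. First, the dominant energy condition has an extension to continuous metrics which is both stable and compatible with the smooth notion. Second, the effective stress-energy tensor of every smooth uniform limit of vacuum spacetimes satisfies the dominant energy condition.
\end{abstract}

\subjclass{53C50; 83C05, 53C23, 53C27}
\keywords{dominant energy condition, uniform convergence, null hypersurface, maximal slice, Dirac operator, backreaction}

\maketitle
\tableofcontents

\section{Introduction}

Energy conditions are inequalities on the second derivatives of a Lorentzian metric. Their main consequences concern causality, lengths and areas, which involve no derivatives at all. This suggests that the conditions themselves should be visible at the level of continuous metrics. The basic test of this expectation is whether they pass to uniform limits.

The goal of this paper is to carry out this test for the dominant energy condition, which is the hypothesis of the spacetime positive mass theorem~\cite{SY81,Wit81}. We use the signature $(-,+,\dots,+)$. Given $\Lambda\in\R$, the stress-energy tensor of a smooth Lorentzian metric $g$ is
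\[
  T_g:=\Ric_g-\tfrac12\Scal_g\,g+\Lambda g .
\]
The metric satisfies the \emph{dominant energy condition} $\DEC(\Lambda)$ if
\[
  T_g(v,w)\geq 0\qquad\text{for all timelike $v,w$ with $g(v,w)<0$.}
\]
It satisfies the \emph{weak energy condition} $\WEC(\Lambda)$ if this holds whenever $v=w$.

\begin{theorem}[Stability of the dominant energy condition]\label{T:main}
Let $g_k$, $k\in\mathbb N$, and $g$ be smooth Lorentzian metrics on a manifold $M$ of dimension $n\geq3$. Assume that $g_k\to g$ locally uniformly. If every $g_k$ satisfies $\DEC(\Lambda)$, then $g$ satisfies $\DEC(\Lambda)$.
\end{theorem}

Part of the proof gives a statement for the weak energy condition. For a perfect fluid, its additional hypothesis says that the pressure grows at most linearly with the energy density.

\begin{theorem}\label{T:weak}
Let $g_k\to g$ be as above, with every $g_k$ satisfying $\WEC(\Lambda)$ in place of $\DEC(\Lambda)$. Assume that $\Scal_{g_k}\geq -C(1+T_{g_k}(v,v))$ for all $g_k$-unit timelike $v$, with $C$ independent of $k$. Then $g$ satisfies $\WEC(\Lambda)$.
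\end{theorem}

We do not know whether the additional hypothesis can be removed.

\subsection{Motivations}

\subsubsection*{Non-smooth spacetimes}
A notion of curvature bound for singular spaces should agree with the classical one on smooth spaces, and it should be stable under convergence. These two requirements guide the synthetic theories of timelike Ricci bounds~\cite{McC20,CM24} and of the null energy condition~\cite{McC24,CMM24,CMM25}. For uniform convergence, they can be met together only if the classical condition is $C^0$-closed among smooth metrics. McCann~\cite{McC24} observed an instability of his synthetic null energy condition, and raised the question of stable non-smooth versions of the weak and dominant energy conditions.

\subsubsection*{Backreaction}
Small and rapid oscillations of a vacuum metric may leave a non-zero stress-energy tensor in the limit. Burnett~\cite{Bur89} conjectured that, under uniform bounds on first derivatives, this tensor is that of massless Vlasov matter. One may ask whether oscillations with unbounded derivatives can produce negative energy, or a flux of energy faster than light.

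\subsubsection*{Scalar curvature}
Gromov~\cite{Gro14} proved that lower bounds on the scalar curvature of Riemannian metrics pass to smooth $C^0$ limits. Bamler~\cite{Bam16} gave a second proof, and Mazurowski--Yao~\cite{MY26} treated convergence in measure in dimension three, under uniform bi-Lipschitz bounds. Through the constraint equations, the dominant energy condition plays for spacetimes the role of a lower scalar curvature bound.

\subsection{Previous contributions on the stability of energy conditions}
Timelike lower Ricci bounds are stable under a measured convergence of Lorentzian spaces, by Cavalletti--Mondino~\cite{CM24}. Their stability under locally uniform convergence of metrics is due to Mondino--Ryborz--S\"amann~\cite{MRS26}.

For the null energy condition, Cavalletti--Manini--Mondino proved stability under $C^1$ convergence in~\cite[Sec.~9]{CMM24}. In~\cite[Sec.~9]{CMM25}, which is the starting point of the present work, they proved it for synthetic null hypersurfaces, assuming that the affine parametrizations of the generators converge. See~\cite{CMM26} for a survey, and~\cite{BGG26} for the difficulties attached to affine parameters in low regularity.

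The results we know for the weak and dominant conditions all assume control of derivatives. Green--Wald~\cite{GW11} showed, in Burnett's framework, that the effective stress-energy tensor is traceless and satisfies the weak energy condition. Burnett's conjecture was proved by Huneau--Luk~\cite{HL19} in $\mathbb U(1)$ symmetry and by Luk--Rodnianski~\cite{LR20} in a double null gauge. Lott~\cite{Lot17} related the sign of the limiting energy density to Gromov's theorem, for constant mean curvature foliations converging in $C^0$ and weakly in $H^1$.

\subsection{Strategy of the proof}
Uniform convergence gives no information on the second fundamental form of a fixed slice. For example, the metrics $-\de t^2+(1+k^{-1}\sin k^2t)^2h$ have large energy density and no momentum density on $\{t=0\}$, whatever $h$ is. The slices must therefore depend on $k$, and have controlled mean curvature. Such slices may be almost null on small sets, so their induced metrics need not converge uniformly. Moreover, the momentum constraint involves the whole second fundamental form. The proof has three parts.

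\subsubsection*{Stable slices}
In Section~\ref{S:slices} we maximize the area plus a non-local quadratic term. The term is chosen to cancel most of the second variation of the area in the limit metric. Its effect on the mean curvature tends to zero. Its effect on the stability inequality remains, and gives a Rellich theorem along the sequence of slices, together with sharp lower semicontinuity of the Dirichlet energy. Using a forcing term to strengthen a stability inequality is in the spirit of Gromov's $\mu$-bubbles~\cite{Gro23}.

\subsubsection*{Concentrated spinors}
In Section~\ref{S:spinors} we use a Dirac operator with a potential, modelled on Witten's harmonic oscillator~\cite{Wit82}; see~\cite{CZ24} for such operators in scalar curvature geometry. Its zero modes concentrate at a prescribed point and measure the scalar curvature of the limit there. They also provide approximate frames with covariant derivative bounded in $L^2$.

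\subsubsection*{Null hypersurfaces}
In Section~\ref{S:null} we prove a maximum principle for null hypersurfaces, in which one of the two hypersurfaces is a limit taken along the sequence $g_k$. For a fixed smooth metric, results of this kind are due to Galloway~\cite{Gal00}, and the underlying monotonicity is that of Hawking's area theorem~\cite{CDGH01}. Only the sign of the expansion is used, so no convergence of affine parameters is needed. In Section~\ref{S:second} we deduce that the second fundamental forms of the slices converge weakly. Witten's identity~\cite{Wit81} then passes to the limit, and Theorem~\ref{T:main} follows in Section~\ref{S:proof}.

\subsection{Applications}

\subsubsection*{Limits of vacuum spacetimes}
Ricci-flat metrics satisfy $\DEC(0)$. Hence the positivity predicted by Burnett's conjecture needs no hypothesis on derivatives.

\begin{corollary}\label{C:vacuum}
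If a smooth Lorentzian metric is a locally uniform limit of smooth Ricci-flat Lorentzian metrics, then it satisfies $\DEC(0)$.
\end{corollary}

For instance, no open subset of anti-de Sitter space is such a limit. Neither is any open subset of $-\de t^2+t^{2q}(\de x_1^2+\de x_2^2+\de x_3^2)$, for $0<q<1/3$. Both examples satisfy the null and strong energy conditions, and the second satisfies the weak one as well.

\subsubsection*{Continuous metrics}
Following Gromov's approach to scalar curvature, say that a continuous Lorentzian metric on $M$ satisfies $\DEC(\Lambda)$ \emph{in the approximate sense} if it is a locally uniform limit of smooth metrics satisfying $\DEC(\Lambda_k)$, with $\Lambda_k\to\Lambda$.

\begin{corollary}\label{C:continuous}
The condition $\DEC(\Lambda)$ in the approximate sense is stable under locally uniform convergence of continuous Lorentzian metrics. For smooth metrics it is equivalent to $\DEC(\Lambda)$.
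\end{corollary}

\section{Basics on spacelike graphs}\label{S:basics}

\subsection{The constraint equations}
Set $d:=n-1\geq2$. Consider a spacelike hypersurface with induced metric $h$, future unit normal $N$, second fundamental form $K=\nabla N$ and mean curvature $H=\tr K$. Let $\mu:=T_g(N,N)$, and let $\jj$ be the restriction of $T_g(N,\cdot)$ to the hypersurface. The Gauss and Codazzi equations give
\begin{equation}\label{E:constraints}
  \Scal_h=2\mu+2\Lambda+|K|^2-H^2,\qquad \jj=\dv K-\de H .
\end{equation}
The condition $\DEC(\Lambda)$ is equivalent to $\mu\geq|\jj|$ for every choice of $N$. It implies that all components of $T_g$ in an orthonormal frame containing $N$ are bounded in absolute value by $\mu$. Notice also that
\begin{equation}\label{E:ricci}
  \Ric_g(N,N)=\mu+\Lambda-\tfrac12\Scal_g .
\end{equation}
Thus, under the hypotheses of either Theorem~\ref{T:main} or Theorem~\ref{T:weak}, all $g_k$-unit timelike vectors $N$ satisfy
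\begin{equation}\label{E:standing}
  T_{g_k}(N,N)\geq0,\qquad \Ric_{g_k}(N,N)\leq C\big(1+T_{g_k}(N,N)\big),
\end{equation}
with $C$ independent of $k$. This is the only curvature assumption used before Section~\ref{S:proof}.

\subsection{The local setting}\label{SS:local}
Fix $p\in M$ and a $g$-unit timelike vector $N_p$. Let $\Sigma$ be a small piece of $\exp_p(N_p^\perp)$. From now on $h,K,H,\mu,\jj$ refer to $\Sigma$ and $g$. By construction,
\begin{equation}\label{E:Kp}
  K(p)=0 .
\end{equation}
In Gaussian coordinates $g=-\de t^2+h_t$, with $h_0=h$. We use $h$-normal coordinates $x$ centred at $p$. We multiply all metrics by a large constant, which only rescales $\Lambda$, and we dilate the coordinates. We may then assume that $g$ is as close as we wish to the Minkowski metric in $C^3([-4,4]\times\overline{B}_4)$, and that
\[
  \ve_k:=\|g_k-g\|_{C^0([-4,4]\times\overline B_4)}
\]
is small for all $k$. Extending the metrics to $\R^n$ with a cut-off, we may regard them as globally hyperbolic. The causal curves considered below never reach the cut-off region.

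We write $B:=B_1\subset\R^d$, $\rho:=1-|x|^2$ and $\mm:=\vol_h$. The space $L^2$ and the pairing $\langle\cdot,\cdot\rangle$ of functions refer to $(B,\mm)$. We have
\[
  \de\!\vol_{g_k}=\vartheta_k\,\de t\,\de\mm,\qquad \vartheta_k=1+Ht+O(t^2)+O(\ve_k).
\]

A Lipschitz function $u(x)$ is \emph{weakly spacelike} for $g_k$ if $\de t-\de u$ is $g_k$-causal at almost every point of its graph. In that case $|\de u|\leq2$. The area element of the graph is $J_k[u]\,\de\mm$, where
\[
  J_k[u]=\vartheta_k\sqrt{-g_k^{-1}(\de t-\de u,\de t-\de u)} .
\]
This is concave in $\de u$, so the area is upper semicontinuous under uniform convergence of weakly spacelike functions. The inequality $\sqrt s\leq(1+s)/2$ gives
\begin{equation}\label{E:area-upper}
  J_k[u]\leq 1+Hu-\tfrac12(1-C|u|)\,|\de u|_h^2+Cu^2+C\ve_k .
\end{equation}
In the other direction,
\begin{equation}\label{E:area-lower}
  J_k[u]\geq 1-|\de u|_h^2-C|u|-C\ve_k\qquad\text{where } |\de u|_h\leq\tfrac12 .
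\end{equation}

We need the following local form of Bartnik's regularity theory.

\begin{theorem}[Bartnik~\cite{Bar88}]\label{T:bartnik}
There is $\sigma_0=\sigma_0(d)>0$ with the following property. Let $\gamma$ be a smooth Lorentzian metric on $[-1,1]\times\overline B_1$, within $\sigma_0$ of the Minkowski metric in $C^0$, and let $F$ be a smooth function on the same set. Let $u$ be weakly spacelike on $B_1$, with $|u|\leq\sigma_0$. Assume that $u$ locally maximizes
\[
  \Area_\gamma(\operatorname{graph}u)+\int_{\{t<u\}}F\,\de\!\vol_\gamma .
\]
Then over $B_{1/2}$ the graph is smooth and spacelike, with mean curvature $-F$. Over $B_{1/4}$ the components of its unit normal are bounded in terms of $d$, $\|\gamma\|_{C^3}$ and $\|F\|_{C^1}$.
\end{theorem}

Let us explain how this is read off from~\cite{Bar88}. By~\cite[Sec.~6]{Bar88}, a locally maximizing hypersurface is regular away from null geodesics which lie in it and extend to its boundary. The height bound excludes those passing over $B_{1/2}$. The last assertion is the interior gradient estimate of~\cite[Sec.~3]{Bar88}, applied with the time functions $t+2\sigma_0-|x-x_0|^2$, $x_0\in B_{1/4}$.

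\section{Stable slices}\label{S:slices}

Let $\Sigma_k$ be the graph of a smooth function $u_k$ on $B$, spacelike for $g_k$. We identify it with $B$. We write $h_k,K_k,H_k,\mu_k,\jj_k$ for its geometric data, and $\de A_k=J_k\,\de\mm$ for its area element. In integrals against $\de A_k$, norms and derivatives refer to $h_k$. For a Lipschitz function $\phi$ with compact support in $B$, set
\[
  \|\phi\|_k^2:=\int_B\big(|\de\phi|^2+V_k\phi^2\big)\,\de A_k,
  \qquad V_k:=|K_k|^2+\mu_k+\rho^{-4}.
\]
The same notation is used for vector fields and spinors, with the covariant derivative in place of $\de$. A sequence of compactly supported Lipschitz fields \emph{has bounded energy} if these norms are bounded.

\begin{theorem}\label{T:slices}
After passing to a subsequence, there are smooth spacelike graphs $\Sigma_k$ over $B$ with the following properties.
\begin{enumerate}
\item $u_k\to0$ uniformly, $\de u_k\to0$ in $L^2$, and $\rho^2(H_k-H)\to0$ uniformly.
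\item For each $k$ there is $c_k>0$ such that $h_k\geq c_kh$ on $B$.
\item Every sequence of functions $\phi_k$ with bounded energy is precompact in $L^2(\rho^{-3}\mm)$. If $\phi_k\to\phi$, then $\phi\in H^1_0(B)$ and
\begin{equation}\label{E:lsc}
  \int|\de\phi|_h^2\,\de\mm\leq\liminf_{k\to\infty}\int|\de\phi_k|^2\,\de A_k .
\end{equation}
The same holds along any subsequence.
\end{enumerate}
\end{theorem}

\subsection{The variational problem}
The functional is built from two non-negative symmetric operators. The first one controls the slices near $\partial B$. The second one produces the compactness in~(3).

Set $r:=\rho^2/100$. Then $|\de r|\leq1/20$, $|\de r|\leq C\sqrt r$, and $B_{4r(x)}(x)\subset B$. Choose a locally finite cover of $B$, with bounded overlap, by balls $B_{r_j}(x_j)$ with $r_j=r(x_j)$. Choose smooth $\chi_j\geq0$ supported in these balls, with $\int\chi_j\,\de\mm=1$ and $\chi_j+r_j|\de\chi_j|\leq Cr_j^{-d}$. Define
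\[
  Sz:=\sum_j r_j^{d-2}\langle z,\chi_j\rangle\chi_j .
\]
Then $0\leq\langle Sz,z\rangle\leq C\int r^{-2}z^2\,\de\mm$ and
\begin{equation}\label{E:S-pointwise}
  r^2|Sz|(x)+r^3|\de Sz|(x)\leq C\sup_{B_{3r(x)}(x)}|z| .
\end{equation}
Summing the Poincar\'e inequalities on the balls, we find $c_0>0$ such that
\begin{equation}\label{E:poincare}
  2c_0\int r^{-2}z^2\,\de\mm\leq\tfrac12\int|\de z|_h^2\,\de\mm+\langle Sz,z\rangle .
\end{equation}

Let $e_i$ be an orthonormal basis of Dirichlet eigenfunctions of $-\Delta_h$ on $B$, with eigenvalues $\ell_i$. For $L>0$ define
\[
  P_Lz:=\sum_i(L-\ell_i)^+\langle z,e_i\rangle e_i,
  \qquad
  \E_L(z):=L\langle z,z\rangle-\langle P_Lz,z\rangle=\sum_i\min(\ell_i,L)\langle z,e_i\rangle^2 .
\]
The operator $P_L$ has a smooth kernel on $\overline B\times\overline B$. Moreover $\E_L(z)\leq\int|\de z|_h^2\,\de\mm$ for $z\in H_0^1(B)$.

Fix an integer $m\geq2$, and put
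\[
  \delta:=\frac1m,\quad L:=m^4,\quad
  a:=(1-\delta)L+\delta c_0r^{-2}-C_0,\quad
  \A:=(1-\delta)P_L+\delta S .
\]
The constant $C_0$ will be chosen below, independently of $m$. By~\eqref{E:poincare}, every $z\in H_0^1(B)$ with $z/r\in L^2$ satisfies
\begin{equation}\label{E:coercive}
  \int\big(|\de z|_h^2-az^2\big)\de\mm+\langle\A z,z\rangle
  \geq\int\Big(\frac\delta2|\de z|_h^2+\delta c_0r^{-2}z^2+C_0z^2\Big)\de\mm .
\end{equation}

Let $\sigma=\sigma(m)\in(0,\sigma_0/2)$ be small. Denote by $\mathcal C_k$ the class of $g_k$-weakly spacelike functions on $B$ with $|u|\leq\sigma r$. For $u\in\mathcal C_k$ set $\hat u(x):=\int_0^{u(x)}\vartheta_k(t,x)\,\de t$ and
\[
  I_k(u):=\int J_k[u]\,\de\mm+\int\!\!\int_0^{u}(at-H)\,\vartheta_k\,\de t\,\de\mm-\tfrac12\langle\A\hat u,\hat u\rangle .
\]
The class $\mathcal C_k$ is compact in the uniform topology, and $I_k$ is upper semicontinuous on it. Let $u_k$ be a maximizer.

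In the next two lemmas $m$ is fixed, and $o(1)$ refers to $k\to\infty$.

\begin{lemma}\label{L:flat}
For suitable $C_0$ and $\sigma$, it holds that $\de u_k\to0$ in $L^2$ and $\sup_B|u_k|/r\to0$.
\end{lemma}

\begin{proof}
{\bf Step 1.} A global estimate.
For $u\in\mathcal C_k$ we have $\hat u=u(1+O(\sigma+\ve_k))$ and $\int_0^ut\vartheta_k\,\de t=\frac12u^2(1+O(\sigma+\ve_k))$. Also $\int_0^uH\vartheta_k\,\de t=Hu+O(u^2+\ve_k)$. Both $a$ and $\A$ define bounded forms on $L^2(r^{-2}\mm)$. Hence~\eqref{E:area-upper} gives
\begin{align*}
  I_k(u)\leq{}&\mm(B)-\tfrac12\Big[\int\big(|\de u|_h^2-au^2\big)\de\mm+\langle\A u,u\rangle\Big]+C_1\int u^2\,\de\mm\\
  &+C_m\sigma\int\big(|\de u|_h^2+r^{-2}u^2\big)\de\mm+C_m\ve_k ,
\end{align*}
where $C_1$ depends only on $g$. Take $C_0:=2C_1$, and then $\sigma$ small. Since $I_k(0)\geq\mm(B)-C\ve_k$, inequality~\eqref{E:coercive} yields
\[
  \int\big(|\de u_k|_h^2+r^{-2}u_k^2\big)\de\mm\leq C_m\ve_k .
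\]
The functions $u_k$ are uniformly Lipschitz, so $u_k\to0$ uniformly.

\smallskip
{\bf Step 2.} The estimate near the boundary.
Suppose that $|u_k(y_k)|\geq\eta s_k$ along a subsequence, where $\eta\in(0,1)$ and $s_k:=r(y_k)$. Then $s_k\to0$ by Step~1. For $\beta\in(0,1)$ set
\[
  b:=\beta s_k\,e^{|x-y_k|/s_k},\qquad \tilde u:=\max(\min(u_k,b),-b),\qquad z:=u_k-\tilde u,\qquad E:=\{z\neq0\}.
\]
Since $|u_k|\leq s_k+|x-y_k|$, the set $E$ lies within distance $Cs_k\log(2/\beta)$ of $y_k$. Since $|\de r|\leq C\sqrt r$, we have $r/s_k\to1$ uniformly on every ball $B_{Rs_k}(y_k)$ with $R$ fixed. On $E$ the Euclidean slope of $\tilde u$ is $b/s_k\leq2\sigma$. Thus $\tilde u\in\mathcal C_k$ for large $k$.

We compare the three terms of $I_k(u_k)$ and $I_k(\tilde u)$. On $E$, by~\eqref{E:area-upper} and~\eqref{E:area-lower},
\begin{align*}
  J_k[u_k]-J_k[\tilde u]&\leq-\tfrac14|\de z|_h^2+Cs_k^{-2}b^2+o(1),\\
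  \int_{\tilde u}^{u_k}(at-H)\vartheta_k\,\de t&=\tfrac12\delta c_0r^{-2}(z^2+2|z|b)+o(1).
\end{align*}
Next, $\hat u_k-\hat{\tilde u}=(1+o(1))z$. Also $|S\tilde u|\leq Cs_k^{-2}b$ on $E$, by~\eqref{E:S-pointwise}. The contribution of $P_L$ is $O(\int|z|\,\de\mm)$. Therefore
\[
  \langle\A\hat u_k,\hat u_k\rangle-\langle\A\hat{\tilde u},\hat{\tilde u}\rangle
  \geq\delta\langle Sz,z\rangle-Cs_k^{-2}\int|z|b\,\de\mm-o(s_k^d).
\]
We insert these estimates in $I_k(u_k)\geq I_k(\tilde u)$. Using $\delta\leq1/2$, \eqref{E:poincare} and Young's inequality, we obtain
\begin{equation}\label{E:caccioppoli}
  \int z^2\,\de\mm\leq C_m\int_Eb^2\,\de\mm+o(s_k^{d+2}),
\end{equation}
with $C_m$ independent of $\beta$.

Put $\Psi_k(\beta):=s_k^{-d-2}\int z^2\,\de\mm$ and $\Psi:=\limsup_k\Psi_k$. On $E$ we have $(|u_k|-b/2)^2-(|u_k|-b)^2\geq b^2/4$. So~\eqref{E:caccioppoli} implies
\[
  \Psi_k(\beta)\leq4C_m\big(\Psi_k(\beta/2)-\Psi_k(\beta)\big)+o(1).
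\]
Hence $\Psi(\beta)\leq q\,\Psi(\beta/2)$, with $q<1$ independent of $\beta$. On the other hand $\Psi(\beta)\leq C\log^d(2/\beta)$. Iterating, we get $\Psi\equiv0$. But the Lipschitz bound and $|u_k(y_k)|\geq\eta s_k$ give $\Psi(\eta/2)>0$, a contradiction.
\end{proof}

\begin{lemma}\label{L:stable}
For large $k$, the graph $\Sigma_k$ of $u_k$ is smooth and spacelike, and $h_k\geq c_kh$ for some $c_k>0$. Moreover $r(H_k-H)\to0$ uniformly. If $m$ is large and $k\geq k(m)$, then every compactly supported Lipschitz function $\phi$ satisfies
\begin{multline}\label{E:stability}
  (1-\delta)\E_L(J_k\phi)+\frac L4\int|1-J_k^2|\phi^2\,\de\mm+c\delta\int\rho^{-4}\phi^2\,\de\mm\\
  \leq\int|\de\phi|^2\,\de A_k+C\int V_k\phi^2\,\de A_k ,
\end{multline}
where $c,C>0$ are independent of $m$ and $k$.
\end{lemma}

\begin{proof}
{\bf Step 1.} Regularity.
Fix $k$ so large that $u:=u_k$ satisfies $|u|\leq\sigma r/2$. The function
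\[
  F(t,x):=a(x)t-H(x)-\A\hat u(x)
\]
is smooth for $x\in B$. For $u'\in\mathcal C_k$ we have, up to an additive constant,
\begin{equation}\label{E:linearized}
  I_k(u')=\int J_k[u']\,\de\mm+\int\!\!\int_0^{u'}F\vartheta_k\,\de t\,\de\mm-\tfrac12\langle\A(\hat u'-\hat u),\hat u'-\hat u\rangle .
\end{equation}
The last term is at least $-C_m\int r^{-2}(u'-u)^2\,\de\mm$. So, for $C'$ large, $u$ is the unique maximizer in $\mathcal C_k$ of the local functional
\[
  u'\mapsto\int J_k[u']\,\de\mm+\int\!\!\int_0^{u'}\big[F-C'r^{-2}(t-u(x))\big]\vartheta_k\,\de t\,\de\mm .
\]

The function in square brackets is only locally Lipschitz, so we approximate it. Replace $u(x)$ in it by a smooth $u^{(j)}$ with $|\de u^{(j)}|\leq3$ and $|u^{(j)}-u|\leq r/j$. Call the resulting function $F_j$, and let $u'_j\in\mathcal C_k$ be a corresponding maximizer. The functionals converge uniformly on $\mathcal C_k$, so $u'_j\to u$ uniformly. For $|t|\leq2r$ we have $r|F_j|+r^2|\de F_j|\leq C_m$.

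Fix $x\in B$. For large $j$, the function $u'_j$ does not touch the obstacles $\pm\sigma r$ over $\overline B_{r(x)}(x)$. We rescale this ball to unit size and apply Theorem~\ref{T:bartnik}. Over $B_{r(x)/4}(x)$ the graph of $u'_j$ is smooth, has mean curvature $-F_j$, and has unit normal bounded independently of $j$ and $x$. The mean curvature equation is then uniformly elliptic, and interior $C^{2,\alpha}$ estimates let us pass to the limit in $j$. We conclude that $h_k\geq c_kh$ on $B$, and that
\[
  H_k=-F\quad\text{on }\Sigma_k .
\]
In particular $u$ is smooth. By Lemma~\ref{L:flat} and~\eqref{E:S-pointwise}, $|H_k-H|=|\A\hat u-au|\leq o(1)/r$.

\smallskip
{\bf Step 2.} The second variation.
Vary $\Sigma_k$ with velocity $\phi N$, where $\phi\in C_c^\infty(B)$. The variation of $\hat u$ is $J_k\phi$. The variation of $H_k$ is $\Delta\phi-(|K_k|^2+\Ric_{g_k}(N,N))\phi$. Since $u$ maximizes~\eqref{E:linearized},
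\begin{equation}\label{E:second-variation}
  \int N(F)\phi^2\,\de A_k-\langle\A(J_k\phi),J_k\phi\rangle
  \leq\int\Big(|\de\phi|^2+\big(|K_k|^2+\Ric_{g_k}(N,N)\big)\phi^2\Big)\de A_k .
\end{equation}
By~\eqref{E:standing}, the right-hand side is bounded by that of~\eqref{E:stability}.

We have no bound on $N$ which is uniform in $k$. However, $J_kN=-\vartheta_k\nabla^{g_k}(t-u)$. Hence $J_kN(t)=1+o(1)$ and $|J_kN(x^i)|\leq C$. On $\Sigma_k$ we have $\partial_tF=a$, and $|\partial_xF|\leq C+o(1)r^{-2}$ by Lemma~\ref{L:flat} and~\eqref{E:S-pointwise}. For $k\geq k(m)$ it follows that
\[
  J_kN(F)\geq(1-\delta)L+\tfrac12\delta c_0r^{-2}-C,\qquad J_k^2\leq1+1/L,
\]
with $C$ independent of $m$. On the other hand,
\[
  \langle\A(J_k\phi),J_k\phi\rangle\leq(1-\delta)\Big(L\int J_k^2\phi^2\,\de\mm-\E_L(J_k\phi)\Big)+C\int r^{-2}\phi^2\,\de A_k .
\]
Insert both estimates in~\eqref{E:second-variation}, and use $L(1-J_k^2)\geq L|1-J_k^2|-2$. The remaining error is
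\[
  C\int\phi^2\,\de\mm\leq C\int|1-J_k^2|\phi^2\,\de\mm+2C\int\phi^2\,\de A_k .
\]
For large $m$, its first part is absorbed on the left. This proves~\eqref{E:stability} for smooth $\phi$, and the Lipschitz case follows by density.
\end{proof}

\subsection{Compactness}

\begin{proof}[Proof of Theorem~\ref{T:slices}]
For each large $m$ choose $k(m)$ as in Lemma~\ref{L:stable}, increasing in $m$, and so large that the three quantities in (1) are at most $1/m$. Relabel the sequence, so that $\delta=1/k$ and $L=k^4$. Then (1) and (2) hold.

Let $\phi_k$ have bounded energy. By~\eqref{E:stability},
\[
  \int|1-J_k|\phi_k^2\,\de\mm\leq Ck^{-4},\qquad \int\rho^{-4}\phi_k^2\,\de\mm\leq Ck .
\]
H\"older's inequality gives $\int\rho^{-3}|1-J_k|\phi_k^2\,\de\mm\leq Ck^{-1/4}$. Hence $\phi_k-J_k\phi_k\to0$ in $L^2(\rho^{-3}\mm)$.

The numbers $\E_{k^4}(J_k\phi_k)$ are bounded, so $J_k\phi_k$ is precompact in $L^2$. It is also bounded in $L^2(\rho^{-4}\mm)$, by the definition of $V_k$. Thus it is precompact in $L^2(\rho^{-3}\mm)$, and so is $\phi_k$.

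If $\phi_k\to\phi$, then~\eqref{E:stability} and Fatou's lemma for the eigenfunction expansion give $\phi\in H_0^1(B)$ and
\begin{equation}\label{E:lsc-weak}
  \int|\de\phi|_h^2\,\de\mm\leq\liminf_{k\to\infty}\int\big(|\de\phi_k|^2+CV_k\phi_k^2\big)\de A_k .
\end{equation}
It remains to remove the potential. For $\eta>0$, let $G(s)$ be the distance from $s$ to the set $\{0\}\cup\{\pm(1+\eta)^j:j\in\mathbb Z\}$. Then $|G(s)|\leq\eta|s|$, and $|\de(G\circ z)|=|\de z|$ almost everywhere for every Sobolev function $z$. Applying~\eqref{E:lsc-weak} to $G\circ\phi_k$ gives~\eqref{E:lsc} up to an error $C\eta^2$. Let $\eta\to0$.
\end{proof}

The slices $\Sigma_k$ are now fixed. By (1), $h_k\to h$ and $J_k\to1$ in measure. Since $h_k\leq Ch$, the cofactor matrix of $h_k$ is bounded. Therefore
\begin{equation}\label{E:cofactor}
  J_k|\de\chi|_{h_k}\leq C|\de\chi|_h\qquad\text{for all }\chi\in C^1(B).
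\end{equation}
Let $E^k_a$ and $E_a$ be the frames obtained from the coordinate frame by the Gram--Schmidt process, for $h_k$ and $h$ respectively. Then $E^k_a\to E_a$ in measure. \emph{We identify tensor fields with their components in these frames.} Convergence of tensor fields means convergence of components. A vector $v\in\R^d$ also denotes the field with those constant components.

\section{Concentrated spinors}\label{S:spinors}

\subsection{A Dirac operator with potential}
On $\mathbb S:=\Lambda^*\R^d$ consider the operators
\[
  c(v):=v\wedge{}-\iota_v,\qquad\hat c(v):=v\wedge{}+\iota_v .
\]
The first is skew-symmetric, with square $-|v|^2$. The second is symmetric, with square $|v|^2$. Every $c(v)$ anticommutes with every $\hat c(w)$. On the trivial bundle $\Sigma_k\times\mathbb S$ define
\[
  \nabla:=\de+\tfrac14\sum_{a,b}h_k(\nabla E^k_a,E^k_b)\,c(E_a^k)c(E_b^k),
  \qquad \mathcal D:=\sum_ac(E_a^k)\nabla_{E_a^k}.
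\]
This is the spin connection. It commutes with $\hat c(v)$ for constant $v$, and $\mathcal D^2=\nabla^*\nabla+\frac14\Scal_{h_k}$; see~\cite[Ch.~II]{LM89}.

Given a smooth section $\psi$ and a constant unit vector $v\in\R^d$, set $\phi:=|\psi|$. Define vector fields $X^v$ and $Z^v$ by
\[
  h_k(X^v,Y):=-\langle c(Y)\hat c(v)\psi,\psi\rangle,\qquad X^v=\phi Z^v,
\]
with $Z^v=0$ where $\psi=0$. Almost everywhere,
\begin{equation}\label{E:bilinear}
  |Z^v|\leq\phi,\qquad|\de\phi|\leq|\nabla\psi|,\qquad|\nabla Z^v|\leq C|\nabla\psi|,\qquad|\nabla X^v|\leq C\phi|\nabla\psi| .
\end{equation}
We write $X^b,Z^b$ when $v$ is the $b$-th basis vector.

For a smooth map $\Phi:B\to\R^d$, set $\B:=\mathcal D+\hat c(\Phi)$. Then
\begin{equation}\label{E:square}
  \B^2=\mathcal D^2+|\Phi|^2+\sum_ac(E_a^k)\,\hat c(E_a^k\Phi).
\end{equation}
Together with~\eqref{E:constraints} this gives, for compactly supported $\psi$,
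\begin{multline}\label{E:bochner}
  \int|\B\psi|^2\,\de A_k=\int\Big[|\nabla\psi|^2+\Big(\frac{\mu_k}2+\frac{|K_k|^2}4\Big)\phi^2\\
  +\Big(\frac\Lambda2-\frac{H_k^2}4+|\Phi|^2\Big)\phi^2-\sum_b\de\Phi^b(X^b)\Big]\de A_k .
\end{multline}

Fix $x_0\in B$. Let $y:\overline B\to\R^d$ be the $h$-normal coordinates determined by the frame $E_a(x_0)$. They are defined on all of $\overline B$, because $h$ is close to the Euclidean metric on $B_4$. Choose a smooth $\omega\geq1$ on $B$, with $\omega=1$ near $x_0$ and $\omega=\rho^{-2}$ near $\partial B$. For $\lambda\geq1$ we take
\[
  \Phi:=\lambda\,\omega\,y .
\]

\begin{lemma}\label{L:zero-mode}
For all $k$ and $\lambda$ there is a smooth, compactly supported section $\psi_k$ with
\[
  \int|\psi_k|^2\,\de A_k=1,\qquad\int|\B\psi_k|^2\,\de A_k\leq1/k .
\]
\end{lemma}

\begin{proof}
In this proof constants may depend on $k$ and $\lambda$, but not on the small parameter $s>0$. By Theorem~\ref{T:slices}(2), there is a metric $h'$ on $\R^d$ which equals $h_k$ on $\{\rho\geq s\}$, is Euclidean outside $B$, and is bounded below independently of $s$.

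Extend $y$ to a smooth map of $\R^d$ which vanishes only at $x_0$ and equals $x$ near infinity. Modify $\omega$ on $\{\rho<s\}$ so that it is comparable to $s^{-2}$, has gradient $O(s^{-3})$, and is constant outside $B$. We obtain a map $\Phi'$ which equals $\Phi$ on $\{\rho\geq s\}$, equals a positive multiple of $x$ near infinity, and satisfies $|\de\Phi'|_{h'}\leq C(1+|\Phi'|^{3/2})$.

For the Euclidean metric and a positive multiple of $x$, the operator $\B$ is Witten's oscillator~\cite{Wit82}. It has discrete spectrum, and its kernel is spanned by a Gaussian $0$-form. So its index from even to odd forms is one. The operator $\B'$ defined by $(h',\Phi')$ is a deformation of it through elliptic operators, constant outside a compact set. Hence $\B'$ has index one, and there is a smooth, rapidly decaying $\psi$ with $\B'\psi=0$ and $\|\psi\|_{L^2(h')}=1$.

By~\eqref{E:square} and $\mathcal D^2\geq0$, we have $\int(|\Phi'|^2-C|\de\Phi'|)|\psi|^2\leq0$. Thus $\int|\Phi'|^2|\psi|^2\leq C$, and the $L^2$ norm of $\psi$ on $\{\rho\leq2s\}$ is at most $Cs^2$. Let $\chi$ be a cut-off which vanishes on $\{\rho\leq s\}$, equals one on $\{\rho\geq2s\}$, and has $|\de\chi|\leq C/s$. Then $\|\B(\chi\psi)\|\leq Cs$ and $\|\chi\psi\|\geq1-Cs^2$. Take $s$ small and normalize.
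\end{proof}

\subsection{Concentration}
Let $\phi_k,X_k^v,Z_k^v$ be the fields associated with $\psi_k$. Define
\[
  \Q_\lambda(\phi):=\int\Big[|\de\phi|_h^2+\Big(|\Phi|^2-\sum_b|\de\Phi^b|_h\Big)\phi^2\Big]\de\mm .
\]
Let $\mathcal H$ be the space of functions on $\R^d$ with squared norm $\int(|\de\phi|^2+|z|^2\phi^2)\,\de z$.

\begin{proposition}\label{P:peak}
For each $\lambda$, the sequence $\psi_k$ has bounded energy. Let $\phi^\lambda$ be the limit of $\phi_k$ along any subsequence. Then $\int(\phi^\lambda)^2\,\de\mm=1$, and the following hold.
\begin{enumerate}
\item $\Q_\lambda(\phi^\lambda)+\int\big(\frac\Lambda2-\frac{H^2}4\big)(\phi^\lambda)^2\,\de\mm\leq0$.
\item As $\lambda\to\infty$, the functions $\lambda^{-d/4}\phi^\lambda$, written in the variable $z=\sqrt\lambda\,y$, converge in $\mathcal H$ to $\pi^{-d/4}e^{-|z|^2/2}$. Moreover,
\[
  \liminf_{\lambda\to\infty}\Q_\lambda(\phi^\lambda)\geq-\tfrac14\Scal_h(x_0).
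\]
\item For every unit $v$, along the same subsequence,
\[
  \limsup_{k\to\infty}\int|Z_k^v-\phi_kv|^2\,\de\mm\leq C/\lambda ,
\]
where $C$ depends neither on $\lambda$ nor on the subsequence.
\end{enumerate}
In particular, if $x_0$ is a Lebesgue point of $\zeta\in L^\infty(B)$, then
\begin{equation}\label{E:lebesgue}
  \lim_{\lambda\to\infty}\int\zeta\,(\phi^\lambda)^2\,\de\mm=\zeta(x_0).
\end{equation}
\end{proposition}

\begin{proof}
{\bf Step 1.} The energy bound.
We have $\rho^{-4}\leq C(1+|\Phi|^2)$ and $H_k^2\leq C+o(1)\rho^{-4}$. By~\eqref{E:cofactor}, $J_k|\de\Phi^b|_{h_k}\leq C\lambda\rho^{-3}$. So~\eqref{E:bochner} gives, for large $k$,
\[
  \|\psi_k\|_k^2\leq C+C\lambda\int\rho^{-3}\phi_k^2\,\de\mm .
\]
Suppose that $\|\psi_k\|_k\to\infty$ along a subsequence. The functions $\phi_k/\|\psi_k\|_k$ have bounded energy and tend to zero in measure. By Theorem~\ref{T:slices}(3) they tend to zero in $L^2(\rho^{-3}\mm)$. This contradicts the last inequality.

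\smallskip
{\bf Step 2.} The limit $k\to\infty$.
The normalization of $\phi^\lambda$ follows from strong convergence. Let $n_k^b$ be the $h_k$-unit vector in the direction of $\nabla\Phi^b$, wherever this gradient is non-zero. Since $|Z_k^b|\leq\phi_k$,
\[
  |\de\Phi^b|\phi_k^2-\de\Phi^b(X_k^b)\geq\tfrac12|\de\Phi^b|\,|Z_k^b-\phi_kn_k^b|^2 .
\]
In~\eqref{E:bochner} we discard the terms containing $\mu_k$ and $K_k$, and use $|\nabla\psi_k|\geq|\de\phi_k|$. The terms containing $H_k^2$ and $|\de\Phi^b|$ converge, by Theorem~\ref{T:slices} and~\eqref{E:cofactor}. For the remaining ones we use~\eqref{E:lsc} and Fatou's lemma. Writing $\phi=\phi^\lambda$, we get
\begin{equation}\label{E:peak}
  \Q_\lambda(\phi)+\int\Big(\frac\Lambda2-\frac{H^2}4\Big)\phi^2\,\de\mm
  +\frac12\limsup_{k\to\infty}\sum_b\int|\de\Phi^b|\,|Z_k^b-\phi_kn_k^b|^2\,\de A_k\leq0 .
\end{equation}
This proves (1).

\smallskip
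{\bf Step 3.} The limit $\lambda\to\infty$.
By (1), $\Q_\lambda(\phi)\leq C$. Since $\sum_b|\de\Phi^b|_h\leq C\lambda+\frac12|\Phi|^2$, it follows that
\begin{equation}\label{E:moment}
  \int\big(|\de\phi|_h^2+\lambda^2|y|^2\phi^2\big)\de\mm\leq C\lambda .
\end{equation}
Let $\varpi:=|y|^2/2$, so that $|\de\varpi|_h=|y|$. In normal coordinates,
\[
  \Delta_h\varpi=d-\tfrac13\Ric_h(y,y)+O(|y|^3),\qquad
  \sum_b|\de y^b|_h=d+\tfrac16\Ric_h(y,y)+O(|y|^3),
\]
with $\Ric_h$ evaluated at $x_0$. Integration by parts gives
\begin{equation}\label{E:ground}
  \Q_\lambda(\phi)=\int\big(|\de\phi+\lambda\phi\,\de\varpi|_h^2+W_\lambda\phi^2\big)\de\mm ,
\end{equation}
where
\[
  W_\lambda:=\lambda\Delta_h\varpi+\lambda^2(\omega^2-1)|y|^2-\sum_b|\de\Phi^b|_h
  \geq-\tfrac\lambda2\Ric_h(y,y)-C\lambda|y|^3 .
\]
Near $x_0$ this inequality follows from the expansions. Away from $x_0$ it follows from $W_\lambda\geq-C\lambda$.

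By~\eqref{E:moment}, $\int W_\lambda\phi^2\,\de\mm\geq-C$. Therefore the first integral in~\eqref{E:ground}, and the last term in~\eqref{E:peak}, are bounded independently of $\lambda$.

The first bound says that the rescaled function $\tilde\phi$ satisfies $\int|\nabla\tilde\phi+z\tilde\phi|^2\,\de z\leq C/\lambda$. This is the quadratic form of $-\Delta+|z|^2-d$, whose kernel is spanned by the Gaussian and which has a spectral gap. As $\tilde\phi\geq0$ and $\int\tilde\phi^2\,\de z\to1$, the convergence in (2) follows, and so does~\eqref{E:lebesgue}. Convergence in $\mathcal H$ also gives
\[
  \lambda\int y^ay^b\phi^2\,\de\mm\to\tfrac12\delta^{ab},\qquad\lambda\int|y|^3\phi^2\,\de\mm\to0 ,
\]
where the second limit uses that $y$ is bounded. Inserting these in~\eqref{E:ground} completes the proof of (2).

Finally, on a fixed neighbourhood of $x_0$, the function $|\de\Phi^b|_{h_k}$ converges in measure to $\lambda|\de y^b|_h\geq\lambda/2$. There $n_k^b$ converges in measure to a field $n^b$ with $|n^b-E_b|\leq C|y|$. The functions $\phi_k^2$ are equi-integrable. So the second bound gives
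\[
  \limsup_{k\to\infty}\int|Z_k^b-\phi_kE_b^k|^2\,\de\mm\leq\frac C\lambda+C\int|y|^2\phi^2\,\de\mm\leq\frac C\lambda ,
\]
where the second moment also controls the integral outside the neighbourhood. Since $Z^v_k$ is linear in $v$, this proves (3).
\end{proof}

The fields $Z^v_k$ allow us to extend the compactness theorem from functions to vector fields.

\begin{corollary}\label{C:vector}
A sequence of vector fields $Y_k$ with bounded energy is precompact in $L^2$.
\end{corollary}

\begin{proof}
The functions $|Y_k|$ are precompact in $L^2$. By truncating and rescaling, we may assume $|Y_k|\leq1$. Fix an index $b$. Along a subsequence, $Y_k^b\weak Y^b$ and $(Y_k^b-Y^b)^2\weak\zeta$, weakly-$*$ in $L^\infty$. We show that $\zeta(x_0)=0$ at every Lebesgue point $x_0$ of $\zeta$.

Take the sections $\psi_k$ concentrated at $x_0$. By~\eqref{E:bilinear}, the functions $h_k(Y_k,Z_k^b)/(1+\phi_k)$ have bounded energy. So, along a further subsequence, $\phi_k\to\phi^\lambda$ and $h_k(Y_k,Z_k^b)$ converges in measure. Being dominated by $\phi_k$, the latter converges in $L^2$. By Proposition~\ref{P:peak}(3), its squared $L^2$ distance from $\phi^\lambda Y_k^b$ is at most $C/\lambda+o(1)$. Hence
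\[
  \int\zeta\,(\phi^\lambda)^2\,\de\mm=\lim_{k\to\infty}\int(\phi^\lambda)^2(Y_k^b-Y^b)^2\,\de\mm\leq C/\lambda .
\]
We conclude by~\eqref{E:lebesgue}.
\end{proof}

\section{Null hypersurfaces under uniform convergence}\label{S:null}

For a function $f$ on $\Sigma$ with $\de f\neq0$, set
\[
  \Theta(f):=\dv\nu+K(\nu,\nu)-H,\qquad\nu:=\nabla f/|\nabla f| .
\]
This is minus the expansion of the level sets of $f$ along the null normal $N-\nu$.

By~\eqref{E:ricci} and~\eqref{E:standing}, there are constants $R_k\geq1$ such that $\Ric_{g_k}\geq-R_k$ on unit timelike vectors in our coordinate region. Choose $\kappa_k>0$ with $\kappa_kR_k\to0$. For a function $f$ on $\Sigma_k$ define the regularized operator
\[
  \Theta_k(f):=\dv w+K_k(w,w)-H_k,\qquad w:=\frac{\nabla f}{W},\quad W:=\sqrt{\kappa_k^2+|\nabla f|^2}.
\]
Up to the sign of $K_k$, this is Jang's operator applied to $f/\kappa_k$.

Let us recall its meaning. Extend $f$ near $\Sigma_k$ to the solution $U$ of $g_k(\nabla U,\nabla U)=-\kappa_k^2$ which increases towards the future. On $\Sigma_k$ we have $\nabla U=\nabla f-WN$. The Hessian of $U$ annihilates $\nabla U$, and its restriction to $\Sigma_k$ is $\nabla^2f-WK_k$. Taking the trace,
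\begin{equation}\label{E:box}
  \Box_{g_k}U=W\,\Theta_k(f)\quad\text{on }\Sigma_k .
\end{equation}
The same computation applies to $g$ and $\Theta$, with $0$ in place of $\kappa_k$.

\subsection{A maximum principle}
We use half-relaxed limits, as in the theory of viscosity solutions~\cite{BP87}.

\begin{proposition}\label{P:max}
Let $D\Subset B$ be a ball, and let $f_k$ be smooth and uniformly bounded on $\overline D$. Set
\[
  f^*(x):=\limsup_{k\to\infty,\ x'\to x}f_k(x').
\]
Let $x_1\in D$. Let $\bar f$ be smooth, with $\de\bar f(x_1)\neq0$, $\bar f(x_1)=f^*(x_1)$, and $\bar f>f^*$ on $\overline D\setminus\{x_1\}$. Assume that, for some $\eta>0$ and all large $k$,
\begin{equation}\label{E:sign}
  \Theta_k(f_k)(x)\geq0\quad\text{whenever }|x-x_1|<\eta\text{ and }f_k(x)>\bar f(x_1)-\eta .
\end{equation}
Then $\Theta(\bar f)(x_1)\geq0$.
\end{proposition}

\begin{proof}
Suppose that $\Theta(\bar f)(x_1)<0$. Near $p_1:=(0,x_1)$, let $\bar U$ be the smooth solution of $g(\nabla\bar U,\nabla\bar U)=0$ which extends $\bar f$ and increases towards the future. By~\eqref{E:box}, $\Box_g\bar U\leq-c<0$ near $p_1$. Choose $t_0>0$ so small that this holds on
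\[
  O:=[t_0,2t_0]\times\overline B_{10t_0}(x_1)
\]
and on a neighbourhood of its causal past in $\{t\geq0\}$, and that this neighbourhood lies over $D$. Passing to a subsequence, we may assume that $f_k(x'_k)\to\bar f(x_1)$ for some $x'_k\to x_1$.

\smallskip
{\bf Step 1.} Extension of $f_k$ to the future.
Let $\leq_k$ and $\tau_k$ be the causal relation and the time separation of $g_k$. For $q$ in the future of $\Sigma_k$ and in the past of a neighbourhood of $O$, define
\[
  U_k(q):=\max\{f_k(x)+\kappa_k\tau_k(x,q):\ x\in\Sigma_k,\ x\leq_kq\}.
\]
Call a maximizer $x$ a \emph{foot point} of $q$. Foot points are chronologically related to $q$. Indeed, $\tau_k(\cdot,q)$ grows at least like a square root when one moves from a null related point into the past of $q$, while $f_k$ is smooth. The function $\tau_k$ is locally Lipschitz on the chronological relation~\cite{McC20}, so $U_k$ is locally Lipschitz.

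By the first variation formula, the maximizing unit speed geodesic $\gamma$ from a foot point to $q$ has initial velocity $(WN-\nabla f_k)/\kappa_k$. If $U_k$ is differentiable at $q$, then $\nabla U_k(q)=-\kappa_k\dot\gamma$. In particular $|\de U_k|\leq C\partial_tU_k$ in coordinates. Since the $U_k$ are uniformly bounded,
\begin{equation}\label{E:BV}
  \sup_k\|U_k\|_{W^{1,1}(O)}<\infty .
\end{equation}

Let $\zeta\geq0$ be Lipschitz on $O$ and vanish on $\partial O$. Assume that $\Theta_k(f_k)\geq0$ at all foot points of $\{\zeta>0\}$. We claim that
\begin{equation}\label{E:area-theorem}
  \int_Og_k^{-1}(\de U_k,\de\zeta)\,\de\!\vol_{g_k}\leq\kappa_kR_k\int_O\zeta\,\de\!\vol_{g_k}.
\end{equation}
The argument is the usual one for the distance from a spacelike hypersurface; see~\cite{BEE96,TG13}. Let $\gamma_x$ be the geodesic from $x\in\Sigma_k$ with the initial velocity above. Let $s_x$ be the supremum of the times $s$ such that $x$ is a foot point of $\gamma_x(s)$. On $\{0<s<s_x\}$ the map $(x,s)\mapsto\gamma_x(s)$ is injective and has no focal points. Its image has full measure, because the cut points are the image of a null set. Write $\mathcal J(x,s)>0$ for its Jacobian.

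At the relevant points $x$, the expansion $\theta=\partial_s\log\mathcal J$ satisfies $\theta(0)\leq0$, by~\eqref{E:box}. The Raychaudhuri equation gives $\theta'\leq R_k$. Hence $\theta\leq R_k$, all lengths being less than one. Thus
\[
  -\int_0^{s_x}\partial_s(\zeta\circ\gamma_x)\,\mathcal J\,\de s\leq R_k\int_0^{s_x}(\zeta\circ\gamma_x)\,\mathcal J\,\de s ,
\]
since the boundary term at $s_x$ has a favourable sign. Integrating in $x$ and multiplying by $\kappa_k$ proves~\eqref{E:area-theorem}.

\smallskip
{\bf Step 2.} The test function.
For $\alpha>0$ set $\xi_k:=(U_k-\bar U+\alpha)^+$ on $O$. Suppose that $q_k\to q$ in $O$, and that foot points $x_k$ of $q_k$ converge to $x$. Limits of $g_k$-causal curves are $g$-causal, so $(0,x)\leq q$ for $g$. Hence
\begin{equation}\label{E:chain}
  \limsup_kU_k(q_k)=\limsup_kf_k(x_k)\leq f^*(x)\leq\bar f(x)\leq\bar U(q).
\end{equation}
Equality throughout forces $x=x_1$. It also forces $q$ to lie on the integral curve of $\nabla\bar U$ through $p_1$, because a causal curve along which $\bar U$ is constant is tangent to $\nabla\bar U$. That curve does not meet the lateral boundary of $O$.

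By compactness, the following therefore hold for every small $\alpha$ and all large $k$. The function $\xi_k$ vanishes on the lateral boundary of $O$, and~\eqref{E:sign} applies at all foot points of $\{\xi_k>0\}$.

By~\eqref{E:BV}, along a subsequence $\xi_k\to\xi$ in $L^1(O)$. By~\eqref{E:chain}, $0\leq\xi\leq\alpha$. On $I^+(p_1)$ we have $\liminf_kU_k\geq\lim_kf_k(x'_k)=\bar f(x_1)$. So $\xi>0$ almost everywhere on $O\cap I^+(p_1)\cap\{\bar U<\bar f(x_1)+\alpha\}$, a set with non-empty interior.

Let $\chi:=\big((t-t_0)(2t_0-t)\big)^3$. Near the two endpoints, $\Box_g\chi=-\chi''+O(|\chi'|)$ is non-positive. Hence $\Box_g\chi\leq C\chi$ on $O$, with $C$ independent of $\alpha$. Set $\zeta_k:=\chi\xi_k$.

\smallskip
{\bf Step 3.} Conclusion.
By~\eqref{E:BV}, we may replace $g_k$ by $g$, with error $o(1)$, in any integral which is linear in $\de\xi_k$. Thus
\[
  \int_Og_k^{-1}(\de\bar U,\de\zeta_k)\,\de\!\vol_{g_k}
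  =-\int_O\zeta_k\Box_g\bar U\,\de\!\vol_g+o(1)
  \geq c\int_O\chi\xi\,\de\!\vol_g+o(1).
\]
Subtracting this from~\eqref{E:area-theorem}, we obtain
\[
  \int_O\Big[\chi\,g_k^{-1}(\de\xi_k,\de\xi_k)+\tfrac12g_k^{-1}\big(\de(\xi_k^2),\de\chi\big)\Big]\de\!\vol_{g_k}
  \leq-c\int_O\chi\xi\,\de\!\vol_g+o(1).
\]
The covectors $\de U_k$ and $\de\bar U+C\ve_k\de t$ are $g_k$-causal and have the same time orientation. So their product is non-positive. On $\{\xi_k>0\}$ we deduce
\[
  g_k^{-1}(\de\xi_k,\de\xi_k)\geq-\kappa_k^2-C\ve_k(1+|\de U_k|).
\]
By~\eqref{E:BV}, the integral of the first term is at least $-o(1)$. The integral of the second converges to $-\frac12\int\xi^2\Box_g\chi\,\de\!\vol_g$. Therefore
\[
  c\int_O\chi\xi\,\de\!\vol_g\leq\tfrac12\int_O\xi^2\Box_g\chi\,\de\!\vol_g\leq C\alpha\int_O\chi\xi\,\de\!\vol_g .
\]
For small $\alpha$ this is a contradiction.
\end{proof}

\subsection{Marginally trapped foliations}
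We apply the maximum principle to foliations of $\Sigma$ with vanishing null expansion. Locally there are many of them.

\begin{lemma}\label{L:foliation}
Let $x_0\in B$, let $\nu_0$ be a unit vector at $x_0$, and let $\eta>0$. Near $x_0$ there is a smooth function $f$ with $\de f\neq0$, $\Theta(f)=0$ and $|\nu-\nu_0|<\eta$.
\end{lemma}

\begin{proof}
Choose coordinates $(x',x^d)$ centred and orthonormal at $x_0$, with $\nu_0=\partial_d$. Dilate them, and the metric, by a large factor. The rescaled data $(h,K)$ converge smoothly to the Euclidean data with $K=0$. So the equation $\Theta=0$ for graphs $x^d=G(x')$ over the unit disc converges to the minimal surface equation. The linearization of the latter at a constant is the Laplacian.

The implicit function theorem in $C^{2,\alpha}$ gives solutions $G_s$ with constant boundary values $s\in[-1,1]$. They are smooth in $(x',s)$, and $G_s(x')-s$ is small in $C^1$ with respect to these variables. Define $f$ by $f(x',G_s(x'))=s$.
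\end{proof}

\begin{proposition}\label{P:approx}
Let $f$ be smooth near $x_0\in B$, with $\de f\neq0$ and $\Theta(f)=0$. On a small ball $D$ centred at $x_0$ there are smooth functions $f_k$ such that $f_k\to f$ uniformly and $\Theta_k(f_k)\to0$ locally uniformly.
\end{proposition}

\begin{proof}
Let $q:=|x-x_0|^2$. The derivative of $\Theta(f+sq)$ at $s=0$ is
\[
  |\nabla f|^{-1}\big(\tr_{\nu^\perp}\nabla^2q+O(|\de q|)\big),
\]
which is positive at $x_0$. So we can choose $D$ such that, for all small $s>0$,
\begin{equation}\label{E:barriers}
  \Theta(f-sq)<0<\Theta(f+sq)\quad\text{on }\overline D .
\end{equation}

{\bf Step 1.} Construction of $f_k$.
Embed a neighbourhood of $\overline D$ in a torus, and extend $f$, $h_k$ and $K_k$ to the torus arbitrarily. Let $b\geq0$ be smooth, with $\{b>0\}=D$, and set $b_k:=b+1/k$. Let $\beta$ be smooth, odd and non-decreasing, with $\beta=0$ on $[-\frac12,\frac12]$ and $\beta(1)=1$. Choose $M_k\geq\sup|\Theta_k(f\pm b_k)|$. We solve on the torus
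\begin{equation}\label{E:jang}
  \Theta_k(f_k)=(f_k-f)+M_k\,\beta\Big(\frac{f_k-f}{b_k}\Big).
\end{equation}

This is Jang's equation with a capillarity term, and it is solved by the continuity method of Schoen--Yau~\cite{SY81}. Namely, multiply $K_k$ and $f$ by a parameter in $[0,1]$. The derivative of the right-hand side with respect to $f_k$ is at least one. So the linearization is invertible, and the maximum principle bounds $f_k$. Differentiating the equation at a maximum of $|\nabla f_k|$ gives $|\nabla f_k|^2\leq C_k|\nabla f_k|$. The equation is then uniformly elliptic, and Schauder theory applies.

By the choice of $M_k$, the functions $f\pm b_k$ are barriers. Hence $|f_k-f|\leq b_k$.

\smallskip
{\bf Step 2.} Convergence.
Define $f^*$ as in Proposition~\ref{P:max}. Then $f^*=f$ on $\partial D$. Suppose that $f^*>f$ somewhere. For small $s>0$, the upper semicontinuous function $f^*-(f-sq)$ attains its maximum at a point $x_1\in D$ with $f^*(x_1)>f(x_1)$.

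Add to $f-sq$ a constant and a small positive multiple of $|x-x_1|^2$. We get a function $\bar f$ touching $f^*$ strictly from above at $x_1$. By~\eqref{E:barriers}, $\Theta(\bar f)(x_1)<0$. By~\eqref{E:jang}, $\Theta_k(f_k)\geq0$ wherever $f_k\geq f$, so~\eqref{E:sign} holds. This contradicts Proposition~\ref{P:max}. Hence $f^*\leq f$.

Reversing both the time orientation and the sign of the functions changes the sign of $\Theta$ and $\Theta_k$. The same argument then gives the opposite inequality, so $f_k\to f$ uniformly on $\overline D$. On each compact subset of $D$ we eventually have $|f_k-f|\leq b_k/2$. There $\Theta_k(f_k)=f_k-f\to0$.
\end{proof}

\section{Convergence of the second fundamental forms}\label{S:second}

Let $f,D,f_k$ be as in Proposition~\ref{P:approx}, and let $w_k$ be the vector field appearing in $\Theta_k(f_k)$. Then, locally uniformly in $D$,
\begin{equation}\label{E:divw}
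  |w_k|\leq1,\qquad\dv w_k=H_k-K_k(w_k,w_k)+o(1).
\end{equation}

\begin{lemma}\label{L:w}
The fields $w_k$ converge in measure on $D$ to $\nu=\nabla f/|\nabla f|$.
\end{lemma}

\begin{proof}
Let $w$ be the weak-$*$ limit of a subsequence. Since $|w_k|\leq1=|\nu|$, it is enough to prove that $w=\nu$. Let $x_0\in D$ be any Lebesgue point of $w$, and put $v:=\nu(x_0)$. Take the sections $\psi_k$ concentrated at $x_0$, and a further subsequence with $\phi_k\to\phi^\lambda$. Let $\chi\in C_c^\infty(D)$ be non-negative, with $\chi(x_0)=1$, and set
\[
  Y_k:=\chi\,(\phi_k^2w_k-X_k^v).
\]
By~\eqref{E:cofactor}, \eqref{E:bilinear} and~\eqref{E:divw}, the integrals $\int|\dv Y_k|\,\de A_k$ are bounded in $k$. As $f_k\to f$ uniformly,
\[
  \int\de(f_k-f)(Y_k)\,\de A_k\to0 .
\]
Now $\de f_k(w_k)\geq|\nabla f_k|-\kappa_k$ and $|X_k^v|\leq\phi_k^2$. So $\de f_k(Y_k)\geq-\kappa_k\chi\phi_k^2$, and hence $\liminf_k\int\de f(Y_k)\,\de A_k\geq0$. By~\eqref{E:cofactor} and Proposition~\ref{P:peak}(3), this gives
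\[
  \int\chi\,\de f(w-v)\,(\phi^\lambda)^2\,\de\mm\geq-C\lambda^{-1/2}.
\]
Letting $\lambda\to\infty$ and using~\eqref{E:lebesgue}, we find $\de f(w)\geq|\nabla f|$ at $x_0$. Since $|w|\leq1$, we conclude that $w(x_0)=\nu(x_0)$.
\end{proof}

\begin{theorem}\label{T:K}
Let $\phi_k$ be functions with bounded energy, converging to $\phi$. Then
\[
  \sqrt{J_k}\,\de\phi_k\weak\de\phi,\qquad\sqrt{J_k}\,\phi_kK_k\weak\phi K
\]
weakly in $L^2(\{\phi\neq0\})$.
\end{theorem}

\begin{proof}
Both sequences are bounded in $L^2$. Let $\Gamma$ and $\Xi$ be their weak limits along a subsequence. Take $f,D,w_k$ as above and $\chi\in C_c^\infty(D)$. We pass to the limit in the identity $\int\dv(\chi\phi_k^2w_k)\,\de A_k=0$. By~\eqref{E:cofactor}, \eqref{E:divw} and Lemma~\ref{L:w},
\[
  \int\Big[\phi^2\de\chi(\nu)+2\chi\phi\,\Gamma(\nu)+\chi\phi^2H-\chi\phi\,\Xi(\nu,\nu)\Big]\de\mm=0 .
\]
Since $\Theta(f)=0$, the same identity holds with $\de\phi$ and $\phi K$ in place of $\Gamma$ and $\Xi$. Therefore
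\begin{equation}\label{E:parity}
  2(\Gamma-\de\phi)(\nu)=(\Xi-\phi K)(\nu,\nu)\qquad\text{a.e.\ on }D\cap\{\phi\neq0\}.
\end{equation}
By Lemma~\ref{L:foliation}, we can choose countably many pairs $(f,D)$ whose normals $\nu(x)$ are dense in the unit sphere at every $x\in B$. So, at almost every point of $\{\phi\neq0\}$, \eqref{E:parity} holds for all unit vectors $\nu$. Its left-hand side is odd in $\nu$, and its right-hand side is even. Both must vanish.
\end{proof}

\section{Stability of the energy conditions}\label{S:proof}

In this section the sections $\psi_k$ are concentrated at $x_0=p$.

\begin{proof}[Proof of Theorem~\ref{T:weak}]
Let $\lambda\to\infty$ in Proposition~\ref{P:peak}(1). By Proposition~\ref{P:peak}(2) and~\eqref{E:Kp}, we get $\Scal_h(p)\geq2\Lambda$. By~\eqref{E:constraints}, this says that $\mu(p)\geq0$. The point $p$ and the vector $N_p$ were arbitrary.
\end{proof}

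\begin{proof}[Proof of Theorem~\ref{T:main}]
Fix a unit vector $v\in\R^d$. We have to prove that $\jj(v)\leq\mu$ at $p$. Write $X_k=X_k^v$ and $Z_k=Z_k^v$.

\smallskip
{\bf Step 1.} Witten's identity on $\Sigma_k$.
We have $|X_k|\leq\phi_k^2$. So the dominant energy condition and~\eqref{E:constraints} give
\[
  \int\mu_k\phi_k^2\,\de A_k\geq\int\jj_k(X_k)\,\de A_k
  =\int\big(H_k\dv X_k-\langle K_k,\nabla X_k\rangle\big)\de A_k .
\]
By the definition of $X_k$,
\[
  |\nabla\psi_k|^2+\tfrac14|K_k|^2\phi_k^2-\tfrac12\langle K_k,\nabla X_k\rangle
  =\sum_a\big|\nabla_{E_a^k}\psi_k+\tfrac12c(K_kE_a^k)\,\hat c(v)\psi_k\big|^2 .
\]
Projecting each term onto $\psi_k/\phi_k$, we see that the sum is at least $|\de\phi_k-\frac12K_k(Z_k,\cdot)|^2$ almost everywhere. So~\eqref{E:bochner} yields
\begin{multline}\label{E:witten}
  \int\Big[\big|\de\phi_k-\tfrac12K_k(Z_k,\cdot)\big|^2+\tfrac12H_k\dv X_k\\
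  +\Big(\frac\Lambda2-\frac{H_k^2}4+|\Phi|^2-\sum_b|\de\Phi^b|\Big)\phi_k^2\Big]\de A_k\leq\frac1k .
\end{multline}

\smallskip
{\bf Step 2.} The limit $k\to\infty$.
Fix $\lambda$. By Theorem~\ref{T:slices} and Corollary~\ref{C:vector}, along a subsequence $\phi_k\to\phi:=\phi^\lambda$ and $Z_k\to Z$ in $L^2$, with $|Z|\leq\phi$.

On $\{\phi>0\}$ the fields $Z_k/\phi_k$, set equal to zero where $\phi_k=0$, are bounded and converge in measure to $Z/\phi$. By Theorem~\ref{T:K},
\[
  \sqrt{J_k}\big(\de\phi_k-\tfrac12K_k(Z_k,\cdot)\big)\weak\de\phi-\tfrac12K(Z,\cdot)
  \quad\text{in }L^2(\{\phi>0\}).
\]
The right-hand side vanishes almost everywhere on $\{\phi=0\}$. So the first term of~\eqref{E:witten} is lower semicontinuous.

For the second term, recall that $\rho^2(H_k-H)\to0$ uniformly. Moreover $\int\rho^{-2}|\dv X_k|\,\de A_k$ is bounded, by~\eqref{E:bilinear} and the energy bound. Hence, by~\eqref{E:cofactor},
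\[
  \int H_k\dv X_k\,\de A_k=-\int\de H(X_k)\,\de A_k+o(1)\to-\int\phi\,\de H(Z)\,\de\mm .
\]
The other terms are treated as in Proposition~\ref{P:peak}. Expanding the square and discarding $\frac14|K(Z,\cdot)|^2$, we obtain
\begin{equation}\label{E:limit}
  \Q_\lambda(\phi)+\int\Big[\Big(\frac\Lambda2-\frac{H^2}4\Big)\phi^2-K(Z,\nabla\phi)-\tfrac12\phi\,\de H(Z)\Big]\de\mm\leq0 .
\end{equation}

\smallskip
{\bf Step 3.} The limit $\lambda\to\infty$.
By Proposition~\ref{P:peak}(3), $Z-\phi v\to0$ in $L^2$. So $\int\phi\,\de H(Z)\,\de\mm\to\de H_p(v)$.

Since $|Z-\phi v|\leq2\phi$, for every $R>0$ we have
\[
  \lambda\int|y|^2|Z-\phi v|^2\,\de\mm\leq\frac{CR^2}\lambda+4\lambda\int_{\{\lambda|y|^2>R^2\}}|y|^2\phi^2\,\de\mm .
\]
Let $\lambda\to\infty$ and then $R\to\infty$. By the convergence in $\mathcal H$, the left-hand side tends to zero. By~\eqref{E:Kp} we have $|K|\leq C|y|$. Together with~\eqref{E:moment}, this shows that $\int K(Z-\phi v,\nabla\phi)\,\de\mm\to0$. Moreover, using~\eqref{E:Kp} again,
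\[
  -\int\phi\,K(v,\nabla\phi)\,\de\mm=\tfrac12\int\phi^2\dv\big(K(v,\cdot)\big)\,\de\mm\to\tfrac12(\dv K)_p(v).
\]
We insert these limits and Proposition~\ref{P:peak}(2) in~\eqref{E:limit}. At $p$ we find
\[
  -\tfrac14\Scal_h+\tfrac12\Lambda+\tfrac12(\dv K-\de H)(v)\leq0 .
\]
By~\eqref{E:constraints} and~\eqref{E:Kp}, this is $\jj(v)\leq\mu$. Since $p$, $N_p$ and $v$ were arbitrary, $g$ satisfies $\DEC(\Lambda)$.
\end{proof}

Corollary~\ref{C:vacuum} is the case of Theorem~\ref{T:main} in which $\Lambda=0$ and $T_{g_k}=0$.

\begin{proof}[Proof of Corollary~\ref{C:continuous}]
Locally uniform convergence is metrizable, so stability follows by a diagonal argument. A smooth metric satisfying $\DEC(\Lambda)$ is approximated by the constant sequence.

Conversely, let a smooth metric $g$ be the limit of smooth metrics satisfying $\DEC(\Lambda_k)$, with $\Lambda_k\to\Lambda$. The condition $\DEC(\Lambda_k)$ implies $\DEC(\Lambda')$ for every $\Lambda'\leq\Lambda_k$. By Theorem~\ref{T:main}, $g$ satisfies $\DEC(\Lambda')$ for all $\Lambda'<\Lambda$. Hence it satisfies $\DEC(\Lambda)$.
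\end{proof}

\end{document}
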